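\documentclass{amsart}
\usepackage{amssymb}

\def\bC{\mathbf{C}}
\def\bE{\mathbf{E}}
\def\bR{\mathbf{R}}
\def\fH{\mathfrak{H}}
\def\cD{\mathcal{D}}
\def\cJ{\mathcal{J}}
\def\cR{\mathcal{R}}
\def\eps{\varepsilon}
\def\g{\gamma}
\def\la{\langle}
\def\ra{\rangle}
\newcommand{\Tr}{\operatorname{trace}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\MKo}{\operatorname{dist_1}}
\newcommand{\dH}{\mathfrak{d}_\hbar}
\newcommand{\Hus}{\widetilde W_\hbar}
\newcommand{\Ent}{\mathsf{H}}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}

\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Rmk}[Thm]{Remark}

\begin{document}

\title[Mean-Field Limit for Arbitrary States]{The Quantum Mean-Field Limit for Arbitrary Initial States, Uniformly in the Planck Constant}
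\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove convergence rates for the mean-field limit of $N$-body quantum dynamics that depend neither on the Planck constant $\hbar\in(0,1]$ nor on the initial state. The force is only assumed bounded and Lipschitz, and errors are measured by a Monge--Kantorovich distance between Husimi functions. Two situations are treated. (a) For every symmetric initial density operator, however entangled, the marginals stay within $N^{-1/2+o(1)}$ of a mixture of tensor powers of Hartree solutions, on any bounded time interval. (b) For weakly correlated data, including all tensor powers and all Slater determinants, a single Hartree solution suffices, and the exponent $1/2$ is then optimal. The proof compares the $N$-body dynamics with one driven by successive position measurements.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

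A system of $N$ identical quantum particles in $\bR^d$, with an even, real pair potential $\Phi$ and coupling constant $1/N$, is described by a density operator $F^N(t)$ on $\fH_N:=\fH^{\otimes N}$, where $\fH:=L^2(\bR^d)$. It solves
\be\label{Ns}
i\hbar\partial_tF^N=[H_N,F^N],\qquad H_N:=\tfrac12\sum_{k=1}^N|p_k|^2+\frac1{2N}\sum_{k,l=1}^N\Phi(x_k-x_l),
\ee
with $p_k:=-i\hbar\nabla_{x_k}$. We take $F^N(0)$ \textit{symmetric}, meaning that it commutes with the permutations of the particles. This covers bosons and fermions. The marginal $F^N_j$ is the partial trace of $F^N$ over $N-j$ particles. For large $N$ one expects the marginals to be governed by the Hartree equation
\be\label{hartree}
i\hbar\partial_t\g(t)=\big[\tfrac12|p|^2+\Phi\star\rho_{\g(t)},\g(t)\big],\qquad\g(0)=\g,
\ee
where $\g$ is a density operator on $\fH$ and $\rho_\g(x):=\g(x,x)$.

In classical mechanics with a Lipschitz force, the corresponding statement needs no hypothesis on the initial law. The empirical measure of every configuration solves the Vlasov equation \cite{BraunHepp,Dobru}, so the marginals of any symmetric solution of the Liouville equation are close to a mixture of tensor powers of Vlasov solutions \cite{GMR}. Our purpose is to prove a quantum version of this fact, with constants independent of $\hbar$.

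For fixed $\hbar$ and factorized data, \eqref{hartree} is derived in \cite{Spohn,BGM,RS,Pickl}. Ammari and Nier \cite{AN} treat general sequences of bosonic states, without a rate. Ammari, Falconi and Pawilowski \cite{AFP} show how a rate assumed for all the initial marginals is transported in time. These results are not uniform as $\hbar\to0$. For fermions with $\hbar=N^{-1/3}$ in dimension $3$, see \cite{EESY} (analytic potentials, short times) and \cite{BPS} (data satisfying semiclassical commutator bounds).

A rate uniform in $\hbar$ for Lipschitz forces was obtained by Golse, Paul and Pulvirenti \cite[Theorem 3.1]{GPP}. They take for $F^N(0)$ a tensor power of a T\"oplitz operator, and combine the BBGKY hierarchy with the estimate of \cite{GMP}. The result is a bound $O((\log\log N)^{-1/2})$ for the distance $\MKo$ between Husimi functions. Guo, Liang and Wang \cite{GLW} reach $O((\log N)^{-1/4})$ under further assumptions on the T\"oplitz operator. Golse and Paul \cite{GP} obtain $O(N^{-1/2})$ for all tensor powers, but with smoother potentials and against smoother test functions. Theorem 3.2 of \cite{GPP} gives $O(1/N)$ for analytic data and potentials and short times. Each of these uniform rates is for a factorized initial state.

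Here we keep the potentials and the distance of \cite[Theorem 3.1]{GPP}, and remove every assumption on the initial state other than symmetry. Theorem \ref{main} approximates the marginals by a mixture of Hartree solutions with error $N^{-1/2+o(1)}$. No bound on energy, moments or entropy is needed. Theorem \ref{chaos} bounds the distance to a single Hartree solution in terms of the initial correlations. It gives the rate $N^{-1/2+o(1)}$, whose exponent is optimal, for the data of \cite[Theorem 3.1]{GPP}, and also for every Slater determinant. Theorem \ref{given} concerns a mixture prescribed in advance.

The proof replaces the empirical measure by a record of measurements. We measure the particles one at a time, each at its own instant, and let the outcome act on the remaining ones as a classical source. Symmetry alone forces this procedure to reproduce the $N$-body dynamics. Conditionally on the record, the state of an unmeasured particle then almost solves \eqref{hartree}.

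Several ingredients are adapted from earlier work. Comparing Heisenberg operators is a noncommutative form of the coupling described in \cite{Sz}. Lemma \ref{loglip} is a version for individual vectors of operator norm estimates such as those of \cite{AP,NP}. The sampled dynamics is related to the random batch method \cite{GJP} and to the generation of nonlinear dynamics by measurement and feedback \cite{LlS}. Lemma \ref{ghost} uses symmetrization by a tangent sequence \cite{dPG}. Lemma \ref{pin} is the entropy argument behind the de Finetti theorems of Brand\~ao--Harrow \cite{BH} and Li--Smith \cite{LS}.

Section \ref{prelim} fixes the tools and Section \ref{results} states the results. Part \ref{coupling} contains the coupling estimates and proves Theorems \ref{chaos} and \ref{given}. Part \ref{conditioning} proves Theorem \ref{main}. The lower bound is proved in the appendix.

\section{Husimi functions, Heisenberg operators, and measurements}\label{prelim}

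Throughout, $\Phi$ is real, even, bounded and $C^1$, and
\be\label{hyp}
K:=-\nabla\Phi,\qquad\|K\|_\infty\le L,\qquad\Lip(K)\le L.
\ee
The letter $C$ denotes constants depending only on $d$ and $L$. We take $N\ge3$ and write $\lambda_\nu:=\sqrt{\log\nu}\ge1$ for $\nu\ge3$. Since $\Phi$ is bounded, \eqref{hartree} defines a global flow on density operators, continuous for the trace norm $\|\cdot\|_1$.

\subsection{The Husimi function.}
For $a=(q,b)\in\bR^{2dj}$, let $|a\ra$ be the coherent state $(\pi\hbar)^{-dj/4}e^{-|x-q|^2/2\hbar+ib\cdot x/\hbar}$. The Husimi function of a density operator $A$ on $\fH_j$ is the probability density $\Hus[A](a):=(2\pi\hbar)^{-dj}\la a|A|a\ra$. With $z:=(x,p)$, its characteristic function is
\be\label{char}
\int e^{i\kappa\cdot a}\,\Hus[A](a)\,da=e^{-\hbar|\kappa|^2/4}\Tr(e^{i\kappa\cdot z}A).
\ee
Let $\MKo$ be the Monge--Kantorovich distance for the cost $\min(1,|a-a'|)$, and set
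$$
\dH(A,B):=\MKo(\Hus[A],\Hus[B]).
$$
This is the distance used in \cite{GPP}. It is jointly convex, and
\be\label{dprop}
\dH(A,B)\le\tfrac12\|\Hus[A]-\Hus[B]\|_{L^1}\le\tfrac12\|A-B\|_1\le1.
\ee
Product couplings give $\dH(A^{\otimes j},B^{\otimes j})\le j\,\dH(A,B)$.

\subsection{Heisenberg operators.}
Let $U(t):=e^{-itH_N/\hbar}$ and $Z_i(t)=(X_i(t),P_i(t)):=U(t)^*z_iU(t)$. Then
\be\label{newton}
\begin{aligned}
X_i(t)&=x_i+tp_i+\int_0^t(t-s)\frac1N\sum_{l=1}^NK(X_i(s)-X_l(s))\,ds,\\
P_i(t)&=p_i+\int_0^t\frac1N\sum_{l=1}^NK(X_i(s)-X_l(s))\,ds.
\end{aligned}
\ee
Likewise $\g(t)=v(t)\g v(t)^*$, where $v(t)$ is the propagator of the Hamiltonian in \eqref{hartree}. The operators $\eta(t):=v(t)^*xv(t)$ and $v(t)^*pv(t)$ obey \eqref{newton} with the force $(K\star\rho_{\g(s)})(\eta(s))$.

Such identities hold on $\Sigma:=\{\psi\in L^2:z\psi\in L^2\}$, which is a core for every $\kappa\cdot z$. This space is invariant under free evolutions, phase space translations and multiplication by bounded Lipschitz functions. By the Dyson series it is also invariant under $U(t)$, $v(t)$ and their inverses. All the propagators below are products of these operators. So when two Heisenberg operators differ by a bounded operator on $\Sigma$, so do their self-adjoint closures, and Duhamel's formula applies: if $\kappa\cdot X=\kappa\cdot Y+\kappa\cdot\delta$ with $\delta$ bounded, then
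\be\label{duhamel}
\|(e^{i\kappa\cdot X}-e^{i\kappa\cdot Y})\Psi\|\le|\kappa|\sup_{0\le\theta\le1}\|\delta\,e^{i\theta\kappa\cdot Y}\Psi\|.
\ee
For a tuple $\delta$ we write $\|\delta\Psi\|^2:=\sum_a\|\delta^a\Psi\|^2$. A mixed state $F$ is represented by the unit vector $F^{1/2}$ in the space of Hilbert--Schmidt operators, on which observables act by left multiplication.

\subsection{Measurements and entropy.}\label{meas}
A \textit{measurement} of a group of particles is a normalized positive operator valued measure $E(d\alpha)$ on their Hilbert space, with outcomes in a Euclidean space. If $G$ is the state of the whole system, the partial trace of $E(d\alpha)G$ over the group can be written $G_\alpha\mathbf P(d\alpha)$. Here $\mathbf P$ is the law of the outcome, and the density operator $G_\alpha$ is the \textit{conditional state} of the other particles. No particle is measured twice, and a measurement may depend measurably on earlier outcomes. The following facts come directly from the definition.

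\begin{itemize}
\item[(M1)] If $G$ is symmetric, so is $G_\alpha$ for almost every $\alpha$.
\item[(M2)] The mean $\bE\,G_\alpha$ is the marginal of $G$. Hence a measurement whose outcome is not used can be omitted.
\item[(M3)] Measurements of distinct particles can be performed in any order compatible with their dependence on one another.
\end{itemize}

The Husimi function is the law of the outcomes when each particle is subjected to the \textit{Husimi measurement} $(2\pi\hbar)^{-d}|a\ra\la a|\,da$.

We write $\Ent(\g):=-\Tr\g\log\g$ and $\Ent(\g'|\g):=\Tr\g'(\log\g'-\log\g)$, and use the following standard facts \cite{OP}. The entropy is nonnegative and concave, and $\Ent(\g)\le\Tr(h\g)+\log\Tr e^{-h}$ for $h\ge0$. The relative entropy of the laws of one measurement in the states $\g'$ and $\g$ is at most $\Ent(\g'|\g)$. Pinsker's inequality $\|\g'-\g\|_1^2\le2\Ent(\g'|\g)$ holds for density operators and for probability measures.

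\section{The results}\label{results}

For a Borel probability measure $\pi$ on the density operators on $\fH$, set
$$
F^\pi_j(t):=\int\g(t)^{\otimes j}\,\pi(d\g),
$$
where $\g(t)$ solves \eqref{hartree}. Assumption \eqref{hyp} is in force in all the statements.

\subsection{The case of arbitrary symmetric data.}

\begin{Thm}\label{main}
Let $0<\hbar\le1$, and let $F^N(0)$ be any symmetric density operator on $\fH_N$.

\noindent
(a) For each $\Phi$ and each $T>0$ there is a probability measure $\pi$ such that, for $1\le j\le N$,
\be\label{mainest}
\sup_{0\le t\le T}\dH\big(F^N_j(t),F^\pi_j(t)\big)\le\frac{Cj^2(\log N)^{3/2}e^{CT\sqrt{\log N}}}{N^{1/2}}.
\ee
(b) There is a probability measure $\pi$, depending only on $F^N(0)$ and $\hbar$, for which \eqref{mainest} holds for all $\Phi$, $T$ and $j$, with $N^{1/4}$ in place of $N^{1/2}$.
\end{Thm}

\begin{Rmk}
The theorem is false in trace norm, even at $t=0$ (compare \cite{CKMR}). Indeed the exchange of two particles has mean $-1$ in a fermionic state, and mean $\int\Tr\g^2\,\pi(d\g)\ge0$ in $F^\pi_2(0)$.
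\end{Rmk}

\subsection{The case of weakly correlated data.}
Let $\g$ be a density operator on $\fH$. For $0\le m<N$, with the convention $F^N_0=1$, set
$$
\eps_m:=\sup_{(E_\alpha)}\sum_\alpha\Big\|\Tr_{m+1}\Big[(I\otimes E_\alpha)\big(F^N_{m+1}(0)-F^N_m(0)\otimes\g\big)\Big]\Big\|_1.
$$
The supremum is over the measurements of particle $m+1$ with finitely many outcomes, and $\Tr_{m+1}$ is the trace over that particle. Clearly $\eps_m\le\|F^N_{m+1}(0)-F^N_m(0)\otimes\g\|_1\le2$. Put
$$
\eps(j):=\max_{0\le m<N}4^{-(m-j)_+}\eps_m.
$$
In particular $\eps(j)\to0$ as $N\to\infty$ if $\|F^N_m(0)-\g^{\otimes m}\|_1\to0$ for each $m$.

\begin{Thm}\label{chaos}
For all $\hbar>0$, all symmetric $F^N(0)$, all $\g$, $T>0$ and $1\le j\le N$,
$$
\sup_{0\le t\le T}\dH\big(F^N_j(t),\g(t)^{\otimes j}\big)\le Cj^{3/2}(\log N)\,e^{CT\sqrt{\log N}}\Big(\eps(j)+\frac1N\Big)^{1/2}.
$$
\end{Thm}

Complex conjugation reverses time and preserves $\eps(j)$ and $\dH$, so the same bound holds on $[-T,0]$.

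\begin{Cor}\label{examples}
One has
$$
\sup_{\hbar>0}\,\sup_{|t|\le T}\dH\big(F^N_j(t),\g(t)^{\otimes j}\big)\le\frac{Cj^2(\log N)\,e^{CT\sqrt{\log N}}}{\sqrt N}
$$
in each of the following cases, where the data may depend arbitrarily on $\hbar$:
\begin{itemize}
\item[(i)] $F^N(0)=\g^{\otimes N}$;
\item[(ii)] $F^N(0)$ is the average over all permutations of $\g_1\otimes\dots\otimes\g_N$, and $\g=\frac1N\sum_l\g_l$;
\item[(iii)] $F^N(0)$ is the projection on the Slater determinant of $N$ orthonormal functions $\phi_l$, and $\g=\frac1N\sum_l|\phi_l\ra\la\phi_l|$.
\end{itemize}
\end{Cor}

Case (i) contains the setting of \cite[Theorem 3.1]{GPP}. Already there, the exponent of $N$ cannot be improved for any nontrivial potential.

\begin{Prop}\label{lower}
If $\Phi$ is not constant, there are T\"oplitz density operators $\g=\g_\hbar$ such that, for $F^N(0)=\g^{\otimes N}$ and each sufficiently small $t>0$,
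$$
\liminf_{\hbar\to0}\dH\big(F^N_1(t),\g(t)\big)\ge\frac{c}{\sqrt N},
$$
with $c>0$ independent of $N$.
\end{Prop}

\subsection{The case of a prescribed mixture.}

\begin{Thm}\label{given}
Let $\hbar>0$, let $F^N(0)$ be symmetric, and let $\pi$ be any probability measure. If $\max(3,j^2)\le M\le N-j$, then for $0\le t\le T$
$$
\dH\big(F^N_j(t),F^\pi_j(t)\big)\le\frac{Cj^{3/2}(\log M)\,e^{CT\sqrt{\log M}}}{\sqrt M}+\tfrac12\big\|F^N_{M+j}(0)-F^\pi_{M+j}(0)\big\|_1.
$$
\end{Thm}

Suppose that $\|F^N_m(0)-F^\pi_m(0)\|_1\to0$ for each $m$, where $\hbar$ and $\pi$ may depend on $N$ in any way. Letting $N\to\infty$ and then $M\to\infty$ shows that the left hand side tends to $0$.

\part{Coupling}\label{coupling}

\section{Two perturbation bounds}

For a bounded Lipschitz function $g:\bR^d\to\bC$, set $|g|_\nu:=\|g\|_\infty+\Lip(g)/\nu$. This norm is submultiplicative.

\begin{Lem}\label{loglip}
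Let $X$ and $Y$ each be a $d$-tuple of commuting self-adjoint operators, with $\kappa\cdot X=\kappa\cdot Y+\kappa\cdot\delta$ for all $\kappa$ and $\delta$ bounded. Let $\nu\ge3$ and $\|\Psi\|\le1$, and assume that
$$
\|\delta\,g(Y)\Psi\|\le D|g|_\nu\quad\hbox{ for all bounded Lipschitz }g.
$$
If $\|f\|_\infty\le L$ and $\Lip(f)\le L$, then
$$
\|(f(X)-f(Y))\Psi\|\le C\big(\lambda_\nu^2D+1/\nu\big).
$$
\end{Lem}

\begin{Lem}\label{husimi}
Let $S$ be a set of $j$ particles, let $\Psi$ be a unit vector, and let $U,U'$ be unitary. Let $A,A'$ be the marginals on $S$ of the states $U\Psi$ and $U'\Psi$. Suppose that the tuples $Z:=(U^*z_iU)_{i\in S}$ and $Z':=(U'^*z_iU')_{i\in S}$ differ by bounded operators, and that, for some $\nu\ge3$,
$$
\|(Z_i-Z'_i)e^{i\kappa\cdot Z'}\Psi\|\le D\quad\hbox{ for all }i\in S\hbox{ and }|\kappa|\le\nu.
$$
Then $\dH(A,A')\le Cj^{3/2}(D+1/\nu)\log\nu$.
\end{Lem}

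Both proofs use the heat kernel $\Gamma_s(a):=(4\pi s)^{-m/2}e^{-|a|^2/4s}$ on $\bR^m$. If $\|f\|_\infty\le1$ and $\Lip(f)\le1$, the heat equation gives
\be\label{heat}
f=f\star\Gamma_1-\int_{\nu^{-2}}^1f_s\star\Gamma_{s/2}\,ds+r,\qquad\|f_s\|_\infty\le\sqrt{\frac ms},\quad\|r\|_\infty\le\frac{\sqrt{2m}}\nu,
\ee
where $f_s:=f\star\Delta\Gamma_{s/2}$ and $r:=f-f\star\Gamma_{\nu^{-2}}$.

Fix $s$ and write $\chi(a):=\Gamma_s(a)^{1/2}=\int\hat\chi(\kappa)e^{i\kappa\cdot a}d\kappa$. A commuting $m$-tuple $X$ on a Hilbert space $\mathcal H$ defines an isometry
$$
\cJ_X:\mathcal H\to L^2(\bR^m;\mathcal H),\qquad(\cJ_X\Psi)(a):=\chi(X-a)\Psi.
$$
By Plancherel's theorem,
\be\label{planch}
\|(\cJ_X-\cJ_Y)\Psi\|^2=\int\|(e^{i\kappa\cdot X}-e^{i\kappa\cdot Y})\Psi\|^2\,(2\pi)^m|\hat\chi(\kappa)|^2d\kappa.
\ee
The weight on the right is the centered Gaussian density with variance $1/8s$ in each coordinate.

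\begin{proof}[Proof of Lemma \ref{loglip}]
By \eqref{duhamel} and the hypothesis,
\be\label{expg}
\|(e^{i\kappa\cdot X}-e^{i\kappa\cdot Y})g(Y)\Psi\|\le D|\kappa|(1+|\kappa|/\nu)|g|_\nu.
\ee
Let $s\ge\nu^{-2}/2$, and let $\varphi$ be bounded with compact support. Letting $\varphi$ act by multiplication in $a$, we have $(\varphi\star\Gamma_s)(X)=\cJ_X^*\varphi\cJ_X$. Therefore
$$
(\varphi\star\Gamma_s)(X)-(\varphi\star\Gamma_s)(Y)=\cJ_X^*\varphi(\cJ_X-\cJ_Y)+(\cJ_X-\cJ_Y)^*\varphi\cJ_Y.
$$
Applied to $\Psi$, the first term has norm at most $CDs^{-1/2}\|\varphi\|_\infty$, by \eqref{planch} and \eqref{expg} with $g=1$. The second term equals
$$
\int\hat\chi(\kappa)(e^{i\kappa\cdot X}-e^{i\kappa\cdot Y})g_\kappa(Y)\,d\kappa,\qquad g_\kappa(y):=\int e^{-i\kappa\cdot a}\varphi(a)\chi(y-a)\,da.
$$
Since $s^{-1/2}\le2\nu$, scaling gives
$$
|g_\kappa|_\nu\le C\|\varphi\|_\infty\|\chi\|_{L^1},\qquad\|\chi\|_{L^1}\int|\hat\chi(\kappa)||\kappa|(1+|\kappa|/\nu)\,d\kappa\le Cs^{-1/2}.
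$$
Using \eqref{expg} again, we obtain
$$
\big\|\big((\varphi\star\Gamma_s)(X)-(\varphi\star\Gamma_s)(Y)\big)\Psi\big\|\le CDs^{-1/2}\|\varphi\|_\infty.
$$
By dominated convergence this holds for all bounded $\varphi$. Insert it in \eqref{heat}, applied to each component of $f/L$. Since $\int_{\nu^{-2}}^1ds/s=2\lambda_\nu^2$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Lemma \ref{husimi}]
Let $m=2dj$. Adjoin a copy of $\fH_j$ in the coherent state $|0\ra$, with canonical operators $(x',p')$. Each of the tuples $X:=Z+(x',-p')$ and $Y:=Z'+(x',-p')$ is commuting. By \eqref{char}, their laws in the state $\tilde\Psi:=\Psi\otimes|0\ra$ are $\mu:=\Hus[A]$ and $\mu':=\Hus[A']$. Using \eqref{duhamel} for $|\kappa|\le\nu$ and the bound $2$ otherwise, we get
$$
\|(e^{i\kappa\cdot X}-e^{i\kappa\cdot Y})\tilde\Psi\|\le D'|\kappa|,\qquad D':=\sqrt j\,D+2/\nu.
$$
Since $\mu\star\Gamma_s(a)=\|(\cJ_X\tilde\Psi)(a)\|^2$, the Cauchy--Schwarz inequality and \eqref{planch} give
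$$
\|(\mu-\mu')\star\Gamma_s\|_{L^1}\le2\|(\cJ_X-\cJ_Y)\tilde\Psi\|\le D'\sqrt{m/2s}.
$$
By \eqref{heat}, $|\int f\,d(\mu-\mu')|\le C(mD'\log\nu+\sqrt m/\nu)$ whenever $\|f\|_\infty\le1$ and $\Lip(f)\le1$. Kantorovich duality concludes the proof.
\end{proof}

Below we often use that $T^a\lambda^b\le Ce^{\lambda T}$ for $\lambda\ge1$ and $0\le b\le a\le3$.

\section{Comparison with one Hartree solution}

\begin{proof}[Proof of Theorem \ref{chaos}]
Since $\dH\le1$, we may assume $j\le\sqrt N$. Set
$$
\lambda:=\lambda_N,\qquad e_0:=(\eps(j)+1/N)^{1/2},\qquad\Psi_0:=F^N(0)^{1/2}.
$$
Let $\eta_i(t)$ be $\eta(t)$ acting on particle $i$, and $\delta_i:=X_i-\eta_i$. By \eqref{newton},
\be\label{diff}
\delta_i(t)=\int_0^t(t-s)\frac1N\sum_l\Big(K(X_i-X_l)-K(\eta_i-\eta_l)+b_{il}\Big)(s)\,ds,
\ee
where $b_{il}(s):=K(\eta_i(s)-\eta_l(s))-(K\star\rho_{\g(s)})(\eta_i(s))$. We estimate $\delta_i$ on the vectors $\Psi=B\Psi_0$, where $\|B\|\le1$ and $B$ acts only on a set $S$ of particles containing $i$.

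\smallskip\noindent
\textit{Step 1: the fluctuation of the force.}
Let $m=|S|$, and let $l\ne l'$ lie outside $S$. Write
$$
B^*\,b_{il}\cdot b_{il'}\,B=\int A(y)\otimes E(dy),
$$
where $E$ is the spectral measure of $\eta_{l'}(s)$. The operator $A(y)$ acts on $S\cup\{l\}$, is norm continuous in $y$, and has norm at most $4L^2$. Moreover $\int A(y)\rho_{\g(s)}(y)\,dy=0$, so the operator above has mean zero in the state $F^N_{m+1}(0)\otimes\g$. Approximating $A$ by simple functions, we get $|\la b_{il}\Psi,b_{il'}\Psi\ra|\le4L^2\eps_{m+1}$. Bounding the terms $l\in S$ and $l=l'$ trivially, we find
\be\label{lln}
\Big\|\frac1N\sum_lb_{il}\Psi\Big\|\le C\Big(\frac mN+\frac1{\sqrt N}+2^{(m-j)_+}\sqrt{\eps(j)}\Big)\le C\,2^{(m-j)_+}e_0.
\ee

\smallskip\noindent
\textit{Step 2: closing the estimate.}
For $\beta>0$, let
$$
\cD:=\sup2^{-(|S|-j)_+}e^{-\beta t}\|\delta_i(t)B\Psi_0\|,
$$
the supremum being over $t\le T$ and all $S,i,B$ as above. It is finite because $K$ is bounded. The operator $g(\eta_i-\eta_l)B$ acts on $S\cup\{l\}$ and has norm at most $\|g\|_\infty$. Hence Lemma \ref{loglip} applies with $Y=\eta_i(s)-\eta_l(s)$, $\nu=N$ and $D=4\cdot2^{(|S|-j)_+}e^{\beta s}\cD$. With \eqref{diff} and \eqref{lln}, it gives
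$$
\cD\le CT^2e_0+C\lambda^2\beta^{-2}\cD.
$$
Taking for $\beta$ a large multiple of $\lambda$ yields $\cD\le CT^2e_0$. The difference of the momenta is given by \eqref{diff} without the factor $t-s$. So, for $|S|=j$,
$$
\big\|\big(Z_i(t)-(v(t)^*zv(t))_i\big)B\Psi_0\big\|\le Ce^{C\lambda T}e_0.
$$

\smallskip\noindent
\textit{Step 3: conclusion.}
Apply Lemma \ref{husimi} with $U'=v(t)^{\otimes N}$ and $\nu=N$. The operator $e^{i\kappa\cdot Z'}$ is an admissible $B$, so
$$
\dH\big(F^N_j(t),v(t)^{\otimes j}F^N_j(0)v(t)^{*\otimes j}\big)\le Cj^{3/2}(\log N)e^{C\lambda T}e_0.
$$
Next,
$$
F^N_j(0)-\g^{\otimes j}=\sum_{m=0}^{j-1}\big(F^N_{m+1}(0)-F^N_m(0)\otimes\g\big)\otimes\g^{\otimes(j-m-1)}.
$$
Apply $v(t)$ and then the Husimi measurement to each particle, starting with particle $m+1$. The $m$th term becomes a function of $L^1$ norm at most $\eps_m$. By \eqref{dprop}, the remaining distance to $\g(t)^{\otimes j}$ is at most $j\eps(j)/2\le je_0$.
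\end{proof}

\begin{proof}[Proof of Corollary \ref{examples}]
It suffices to show that $\eps_m\le2m/N$, since then $\eps(j)\le2j/N$. In case (i), $\eps_m=0$. In case (ii), $F^N_m(0)\otimes\g$ is $(1-\frac mN)F^N_{m+1}(0)$ plus $\frac mN$ times a density operator.

In case (iii), let $V$ be the span of the $\phi_l$. For a subspace $W$, let $\sigma_m(W)$ be the projection on $\bigwedge^mW$ divided by its trace. Then $F^N_m(0)=\sigma_m(V)$. After compressing the measurement to $V$ and refining it, we may assume $E_\alpha=c_\alpha|\psi_\alpha\ra\la\psi_\alpha|$, with unit vectors $\psi_\alpha\in V$ and $\sum c_\alpha=N$. Computing in a basis of $V$ containing $\psi_\alpha$, we find
$$
\Tr_{m+1}\big[(I\otimes E_\alpha)\sigma_{m+1}(V)\big]=\frac{c_\alpha}N\,\sigma_m(V\cap\psi_\alpha^\perp).
$$
The ranges of $\sigma_m(V\cap\psi_\alpha^\perp)$ and $\sigma_m(V)$ are nested, and their dimensions have ratio $1-m/N$. So these two states differ by $2m/N$ in trace norm.
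\end{proof}

\section{Comparison with a sampled dynamics}\label{sampled}

Fix $T>0$ and an integer $M\ge3$. Set $\tau:=T/M$, and partition $[0,T]$ into consecutive intervals $I_1,\dots,I_M$ of length $\tau$. A \textit{record} is a sequence $\omega=(t_n,y_n)_{n\le M}$ with $t_n\in I_n$ and $y_n\in\bR^d$.

For $s\in I_k$, let $u_\omega(s)$ be the one-particle free evolution from $0$ to $s$, interrupted at each time $t_n$ with $n<k$ by the kick $e^{-i\tau\Phi(x-y_n)/\hbar}$. Thus $u_\omega(s)$ depends only on the first $k-1$ entries of $\omega$. With $\xi(s):=u_\omega(s)^*xu_\omega(s)$,
\be\label{kick}
\begin{aligned}
\xi(s)&=x+sp+\tau\sum_{n<k}(s-t_n)K(\xi(t_n)-y_n),\\
u_\omega(s)^*p\,u_\omega(s)&=p+\tau\sum_{n<k}K(\xi(t_n)-y_n).
\end{aligned}
\ee

We produce a random record from the initial state $F^N(0)$ as follows. For $n=1,\dots,M$ in turn, draw $t_n$ uniformly in $I_n$, independently of the past. Then measure $\xi(t_n)$ on particle $n$, and call the outcome $y_n$. Let $G^\omega$ be the conditional state of the other particles, and set
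\be\label{Fbar}
\bar F_j(t):=\bE\big[u_\omega(t)^{\otimes j}\,G^\omega_j\,u_\omega(t)^{*\otimes j}\big].
\ee

\begin{Prop}\label{sample}
Let $\hbar>0$, let $F^N(0)$ be symmetric, and let $j^2\le M\le N-j$. Then
$$
\sup_{0\le t\le T}\dH\big(F^N_j(t),\bar F_j(t)\big)\le\frac{Cj^{3/2}(\log M)e^{C\lambda_MT}}{\sqrt M}.
$$
\end{Prop}

\begin{proof}
\textit{Step 1: Heisenberg form of the sampling.}
Fix the times $t_n$. For $s\in I_k$ and $i\ge k$, let $[u(s)]_i$ be the unitary on $\fH_N$ that acts on the $i$th variable as $u_\omega(s)$, with $y_n$ replaced by the coordinate $x_n$ for $n<k$. Put $V_0:=I$ and $V_k:=[u(t_k)]_kV_{k-1}$, and define
$$
\bar Z_i(s)=(\bar X_i(s),\bar P_i(s)):=V_{k-1}^*[u(s)]_i^*\,z_i\,[u(s)]_iV_{k-1}.
$$
The factor $[u(t_l)]_l$ commutes with $x_n$ for $n<l$. It also commutes with $z_i$ and $[u(s)]_i$ for $k\le l<i$. So $V_{k-1}$ can be replaced in this definition by any $V_l$ with $k\le l<i$, and $\bar X_n(t_n)=V_l^*x_nV_l$ for $l\ge n$. Conjugating \eqref{kick} by $V_{k-1}$ gives
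\be\label{barnewton}
\bar X_i(s)=x_i+sp_i+\tau\sum_{n<k}(s-t_n)K\big(\bar X_i(t_n)-\bar X_n(t_n)\big),
\ee
and the corresponding formula for $\bar P_i(s)$.

Measuring $x_1,\dots,x_M$ after applying $V_M$ is exactly the procedure that defines the record. Let $S_0:=\{M+1,\dots,M+j\}$. Then $\bar F_j(t)$ is the marginal on $S_0$ of the state evolved by $\prod_{i\in S_0}[u(t)]_i\,V_M$, averaged over the times.

\smallskip\noindent
\textit{Step 2: the sampling error.}
Let $S$ be a set of particles and $i\in S$. Let $\Psi$ be a Hilbert--Schmidt operator of norm at most $1$ that commutes with the permutations of the complement $S^c$. Freeze the times $t_n$ with $n\in S$ at arbitrary values. Denote by $\|\cdot\|_S$ the mean square Hilbert--Schmidt norm with respect to the other times.

Let $s\in I_k$ with $k\le i$, and let $w(r)$ be either $s-r$ or $1$ on $[0,s]$. Set
$$
A_l(r):=w(r)K(X_i(r)-X_l(r)),\qquad\cR:=\int_0^s\frac1N\sum_lA_l(r)\,dr-\tau\sum_{n<k}A_n(t_n).
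$$
These operators involve the $N$-body dynamics only. We claim that
\be\label{Rest}
\|\cR\Psi\|_S\le CT\|w\|_\infty\big(M^{-1/2}+|S|/M\big).
\ee
This is trivial if $|S|\ge M$, so let $|S|<M$. Put
$$
B_{nl}:=\frac1\tau\int_{I_n}A_l(r)\,dr,\qquad\bar B_n:=\frac1{|S^c|}\sum_{l\in S^c}B_{nl}.
$$
Discard the interval $I_k$ and the indices $n\in S$, and replace the average over all $l$ by the average over $S^c$. This changes $\cR$ by at most $C\tau|S|\|w\|_\infty$ in norm. What is left is
$$
\tau\sum_{n<k,\,n\in S^c}(B_{nn}-A_n(t_n))-\tau\sum_{n<k,\,n\in S^c}(B_{nn}-\bar B_n).
$$
The terms of the first sum are independent and centered. Its contribution is therefore at most $C\tau\sqrt M\|w\|_\infty$.

For the second sum, let $\psi_{nl}:=(B_{nl}-\bar B_n)\Psi$, so that $\sum_{l\in S^c}\psi_{nl}=0$. Since $H_N$ and $\Psi$ commute with the permutations of $S^c$, the product $\la\psi_{nl},\psi_{n'l'}\ra$ is the same for all pairs $l\ne l'$ in $S^c$. Summing over $l'$, we obtain for $n\ne n'$ in $S^c$
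$$
\la\psi_{nn},\psi_{n'n'}\ra=-\frac{\la\psi_{nn},\psi_{n'n}\ra}{|S^c|-1}.
$$
The sum has at most $\min(M,|S^c|)$ terms, so $\|\sum_n\psi_{nn}\|^2\le CM\|w\|_\infty^2$. This proves \eqref{Rest}.

\smallskip\noindent
\textit{Step 3: closing the estimate.}
Let $\delta_i:=X_i-\bar X_i$. By \eqref{newton} and \eqref{barnewton}, with $w(r)=s-r$,
\be\label{diff2}
\delta_i(s)=\cR+\tau\sum_{n<k}(s-t_n)\Big(K(X_i-X_n)-K(\bar X_i-\bar X_n)\Big)(t_n).
\ee
Define
$$
\cD:=\sup2^{-(|S|-j)_+}e^{-\beta k\tau}\|\delta_i(s)\Psi\|_S<\infty,
$$
the supremum being over all the choices allowed in Step 2, including the frozen times.

To bound the $n$th term of \eqref{diff2}, freeze $t_n$ as well, and set $Y:=X_i(t_n)-X_n(t_n)$. The vector $g(Y)\Psi$ does not depend on the unfrozen times, and it commutes with the permutations of $(S\cup\{n\})^c$. Both $\delta_i(t_n)$ and $\delta_n(t_n)$ are of the kind appearing in $\cD$, with $k=n$. Lemma \ref{loglip} therefore applies for the norm $\|\cdot\|_{S\cup\{n\}}$, with $\nu=M$ and $D=4\cdot2^{(|S|-j)_+}e^{\beta n\tau}\cD$. If $n\notin S$, we then average over $t_n$.

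Now $s-t_n\le2(k-n)\tau$ and $\tau^2\sum_{r\ge1}re^{-\beta r\tau}\le\beta^{-2}$. With \eqref{Rest} and $j\le\sqrt M$, we get
$$
\cD\le CT^2M^{-1/2}+C\lambda_M^2\beta^{-2}\cD.
$$
So $\cD\le CT^2M^{-1/2}$ when $\beta$ is a large multiple of $\lambda_M$. Treating the momenta in the same way with $w=1$, we find
$$
\|(Z_i(t)-\bar Z_i(t))\Psi\|_{S_0}\le Ce^{C\lambda_MT}M^{-1/2},\qquad i\in S_0.
$$
This applies to $\Psi=\exp(i\kappa\cdot(Z_l(t))_{l\in S_0})F^N(0)^{1/2}$, which commutes with the permutations of $S_0^c$. We conclude by Lemma \ref{husimi}, with $U'=U(t)$ and $\nu=M$, in the space of square integrable functions of the times.
\end{proof}

\begin{proof}[Proof of Theorem \ref{given}]
The operator $\bar F_j(t)$ is the image of $F^N_{M+j}(0)$ under a positive trace preserving linear map that does not depend on $N$. Apply Proposition \ref{sample} to $F^N$, and also to the $N'$-body solution with initial state $F^\pi_{N'}(0)$. By \eqref{dprop}, the distance between their $j$th marginals obeys the announced bound for all $N'\ge N$. As $N'\to\infty$, the $j$th marginal of the second solution tends to $F^\pi_j(t)$ for $\dH$, by Corollary \ref{examples} (i) and convexity.
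\end{proof}

\part{Conditioning}\label{conditioning}

\section{Localized data}

We first prove Theorem \ref{main} for particles that carry a label indicating where they are in phase space. In this section the one-particle space is $\fH\otimes\bC^N$. The Hamiltonians do not act on $\bC^N$, and this factor is traced out in Husimi functions. Part \ref{coupling} holds unchanged in this setting, and tracing out the labels commutes with \eqref{Ns} and \eqref{hartree}.

Given $a_1,\dots,a_N\in\bR^{2d}$, let $h$ be the direct sum of the harmonic oscillators $|z-a_l|^2$ for $1\le l\le N$.

\begin{Prop}\label{local}
Let $N^{-2}\le\hbar\le1$. Let $F^N(0)$ be a symmetric density operator on $(\fH\otimes\bC^N)^{\otimes N}$ such that $\Tr(hF^N_1(0))\le N^4$. Then both conclusions of Theorem \ref{main} hold, with a constant independent of the points $a_l$.
\end{Prop}

As $\dH\le1$, we may assume that $N$ is large, $j\le N^{1/4}$ and $T\le N$. We write $\lambda:=\lambda_N$ and $N_1:=\lfloor N/3\rfloor$, and use the sampling of Section \ref{sampled} with $M\le N_1$.

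Let $\Pi$ be the spectral projection of $h$ on $[0,N^8]$. The eigenvalues of $|z|^2$ are $\hbar(2n_1+\dots+2n_d+d)$. Hence
\be\label{dim}
\operatorname{rank}\Pi\le N(N^8/\hbar)^d\le N^C,\qquad\Ent(F^N_1(0))\le1+\log\Tr e^{-h/N^4}\le C\log N.
\ee

\subsection{From self-consistency to the Hartree equation.}
Fix a record $\omega$ and a one-particle density operator $\g$. Let $\rho_s$ be the law of $\xi(s)$ in the state $\g$. The difference between the kicks and the mean field generated by $\g$ is measured by
$$
Q_k:=\sum_{n<k}\Big(\tau K(\xi(t_n)-y_n)-\int_{I_n}(K\star\rho_s)(\xi(s))\,ds\Big),\qquad\sigma(\omega,\g):=\max_{k\le M}\|Q_k\Pi\|.
$$
Clearly
\be\label{sigmalip}
|\sigma(\omega,\g)-\sigma(\omega,\g')|\le CT\|\g-\g'\|_1.
\ee

\begin{Lem}\label{consistent}
If $\Tr(h\g)\le N^6$, then for $0\le t\le T$
$$
\dH\big(u_\omega(t)\g u_\omega(t)^*,\g(t)\big)\le C(\log N)e^{C\lambda T}\big(\sigma(\omega,\g)+1/M\big).
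$$
\end{Lem}

\begin{proof}
Write $u=u_\omega$ and $\sigma=\sigma(\omega,\g)$, and introduce the norm
$$
\|\phi\|_*^2:=\|\phi\|^2+N^{-6}\|h^{1/2}\phi\|^2.
$$
Then $\|(I-\Pi)\phi\|\le\|\phi\|_*/N$, so that $\|Q_k\phi\|\le C(\sigma+\tau)\|\phi\|_*$. The spectral decomposition $\g=\sum_l\mu_l|\phi_l\ra\la\phi_l|$ satisfies $\sum_l\mu_l\|\phi_l\|_*^2\le2$.

By \eqref{kick}, $z$ differs from $u(s)^*(x-sp,p)u(s)$ by operators of norm at most $C(1+T)^2$. As $\hbar\le1$ and $T\le N$, this gives
$$
\|[z,g(\xi(s))]\|\le CN^3|g|_N,\qquad\|[z,u(s)^*e^{i\kappa\cdot z}u(s)]\|\le CN^3\quad\hbox{ for }|\kappa|\le N.
$$
These operators do not act on the labels. Hence, for $|\kappa|\le N$,
\be\label{star}
\|g(\xi(s))\phi\|_*\le C|g|_N\|\phi\|_*,\qquad\|u(s)^*e^{i\kappa\cdot z}u(s)\phi\|_*\le C\|\phi\|_*.
\ee

Let $t\in I_k$. In \eqref{kick} and in the integral formula for $\eta(t)$, the weights $t-t_n$ and $t-s$, for $s\in I_n$, differ from $(k-n)\tau$ by at most $\tau$. Therefore
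\be\label{diff3}
\begin{aligned}
\xi(t)-\eta(t)&=\tau\sum_{l\le k}Q_l+\int_0^t(t-s)\Theta(s)\,ds+O(T\tau),\\
u(t)^*p\,u(t)-v(t)^*p\,v(t)&=Q_k+\int_0^t\Theta(s)\,ds+O(\tau),
\end{aligned}
\ee
with remainders in operator norm, where
$$
\Theta(s):=(K\star\rho_s)(\xi(s))-(K\star\rho_{\g(s)})(\eta(s)).
$$

Let $\cD$ be the supremum of $e^{-\beta t}\|(\xi(t)-\eta(t))\phi\|$ over $t\le T$ and $\|\phi\|_*\le1$. Lemma \ref{loglip} and \eqref{star} give
$$
\|(f(\xi(s))-f(\eta(s)))\phi\|\le C(\lambda^2e^{\beta s}\cD+1/N)\|\phi\|_*
$$
for $f=K\star\rho_{\g(s)}$, and also for $f=K(q-\cdot)$ with $q\in\bR^d$. The second choice, applied to the $\phi_l$, bounds
$$
(K\star\rho_s-K\star\rho_{\g(s)})(q)=\sum_l\mu_l\big\la\phi_l,\big(K(q-\xi(s))-K(q-\eta(s))\big)\phi_l\big\ra
$$
uniformly in $q$. Together they yield $\|\Theta(s)\phi\|\le C(\lambda^2e^{\beta s}\cD+1/N)\|\phi\|_*$.

By \eqref{diff3}, $\cD\le CT(\sigma+\tau)+C\lambda^2\beta^{-2}\cD$. Taking for $\beta$ a large multiple of $\lambda$ and using both lines of \eqref{diff3}, we obtain
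$$
\|(u(t)^*zu(t)-v(t)^*zv(t))\phi\|\le Ce^{C\lambda T}(\sigma+\tau)\|\phi\|_*.
$$
By the second inequality in \eqref{star}, Lemma \ref{husimi} applies with $\Psi=\g^{1/2}$, $U'=u(t)$ and $\nu=N$. This proves the lemma.
\end{proof}

\subsection{Conditional states are self-consistent.}

\begin{Lem}\label{ghost}
Produce the random record $\omega$, and perform any further measurements on particles $N_1+1,\dots,2N_1$, possibly depending on $\omega$. Let $\alpha$ denote their outcomes, and let $\g$ be the conditional state of one unmeasured particle given $(\omega,\alpha)$. Then
$$
\bE\,\sigma(\omega,\g)\le CT\sqrt{\frac{\log N}M}.
$$
\end{Lem}

\begin{proof}
For each $n\le M$, draw a new independent uniform time $t'_n\in I_n$, and measure $\xi(t'_n)$ on particle $2N_1+n$. Call the outcome $y'_n$, and set
$$
d_n:=\tau\big(K(\xi(t_n)-y_n)-K(\xi(t'_n)-y'_n)\big)\Pi,\qquad\mathcal M_k:=\sum_{n<k}d_n.
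$$
Given $(\omega,\alpha)$, the pair $(t'_n,y'_n)$ has law $\tau^{-1}ds\,\rho_s(dy)$, by (M1). So $Q_k\Pi=\bE[\mathcal M_k\,|\,\omega,\alpha]$, and Jensen's inequality gives
$$
\bE\,\sigma(\omega,\g)\le\bE\max_k\|\mathcal M_k\|.
$$

The right hand side does not involve $\alpha$. By (M2) and (M3), we may omit that measurement and treat the pairs of particles $(n,2N_1+n)$ in the order $n=1,\dots,M$. Given the outcomes for the first $n-1$ pairs, the operators $\xi(s)$ with $s\in I_n$ are fixed, and the remaining state is symmetric. The same measurement is then applied to both particles of the $n$th pair. Hence $(t_n,y_n)$ and $(t'_n,y'_n)$ are conditionally exchangeable, and $d_n$ has the same conditional law as $-d_n$. In particular $\mathcal M_k$ is a martingale.

We argue on each of the $d$ components. For the Schatten norms with $r\ge2$, the inequality of Ball, Carlen and Lieb \cite{BCL} implies
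$$
\tfrac12\big(\|A+B\|_r^2+\|A-B\|_r^2\big)\le\|A\|_r^2+(r-1)\|B\|_r^2.
$$
By induction, $\bE\|\mathcal M_M\|_r^2\le(r-1)\sum_n\bE\|d_n\|_r^2$. Take $r:=2+\log\operatorname{rank}\Pi$. Then $\|d_n\|_r\le2e\tau L$, and $r\le C\log N$ by \eqref{dim}. Doob's inequality for the submartingale $\|\mathcal M_k\|_r$ gives $\bE\max_k\|\mathcal M_k\|^2\le CM\tau^2\log N$.
\end{proof}

\subsection{Removing the remaining correlations.}

\begin{Lem}\label{pin}
Suppose that some of the first $N_1$ particles, possibly none, have been measured. One can go on to measure particles among $N_1+1,\dots,2N_1$ so that the resulting conditional one-particle state $\g$ has the following property. If any $i\le N_1/2$ further particles are measured, and $\g'$ is the new conditional one-particle state, then
$$
\bE\,\Ent(\g'|\g)\le\frac{Ci\log N}N.
$$
\end{Lem}

\begin{proof}
For $0\le r\le N_1$, let $\mathcal E(r)$ be the infimum of $\bE\,\Ent(\g)$ over all ways of continuing with successive measurements on at most $r$ more particles. By (M1), it does not matter which particles are used. By concavity and \eqref{dim}, $0\le\mathcal E(r)\le s_0:=C\log N$.

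Choose $r$ minimizing $\mathcal E(r)+2rs_0/N_1$. Comparison with $r=0$ shows that $r\le N_1/2$. Minimality then gives $\mathcal E(r)-\mathcal E(r+i)\le2is_0/N_1$ for $i\le N_1/2$. Choose measurements that achieve $\mathcal E(r)$ to within $s_0/N_1$. By (M2), $\g$ is the conditional mean of $\g'$, so
$$
\bE\,\Ent(\g'|\g)=\bE\,\Ent(\g)-\bE\,\Ent(\g')\le(2i+1)s_0/N_1.
$$
This proves the claim for $i\ge1$, and the case $i=0$ is trivial.
\end{proof}

\subsection{End of the proof of Proposition \ref{local}.}
The two assertions differ in the order of the measurements.

\begin{itemize}
\item[(a)] Take $M=N_1$. Produce the record first, then apply Lemma \ref{pin}.
\item[(b)] Take $M=\lceil\sqrt N\rceil$. Apply Lemma \ref{pin} first, then produce the record.
\end{itemize}

In both cases, let $\g$ be the random state given by Lemma \ref{pin}, and let $\pi$ be its law after tracing out the label. In case (b), $\pi$ involves neither $\Phi$ nor $T$. Let $G$ be the conditional state of the unmeasured particles after both stages, and write $u=u_\omega(t)$. By (M2) and (M3), \eqref{Fbar} holds with $G$ in place of $G^\omega$. By convexity,
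\be\label{split}
\dH\big(\bar F_j(t),F^\pi_j(t)\big)\le\bE\,\dH\big(u^{\otimes j}G_ju^{*\otimes j},(u\g u^*)^{\otimes j}\big)+j\,\bE\,\dH\big(u\g u^*,\g(t)\big).
\ee

For the first term, apply $u$ and then the Husimi measurement to $j$ further particles in turn. Let $\g^{(i)}$ be the conditional one-particle state after $i$ of these measurements, so that $\g^{(0)}=G_1$. The outcomes have law $\Hus[u^{\otimes j}G_ju^{*\otimes j}]$. Given the first $i$ of them, the next one has law $\Hus[u\g^{(i)}u^*]$. By the chain rule for relative entropy, Section \ref{meas} and \eqref{dprop}, the first term is at most
$$
\Big(\tfrac12\sum_{i=0}^{j-1}\bE\,\Ent(\g^{(i)}|\g)\Big)^{1/2}.
$$
The state $\g^{(i)}$ comes from $\g$ by measuring $i$ particles in case (a), and $M+i$ particles in case (b). By Lemma \ref{pin}, this quantity is at most $Cj\sqrt{\log N}\,M^{-1/2}$ in both cases.

For the second term, note that $\bE\Tr(h\g)\le N^4$. So the hypothesis of Lemma \ref{consistent} fails with probability at most $N^{-2}$. Lemma \ref{ghost} bounds $\bE\,\sigma(\omega,\g^{(0)})$ in both cases, using (M3) in case (b). In case (a), $\g=\g^{(0)}$. In case (b), Lemma \ref{pin} and Pinsker's inequality give
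$$
\bE\|\g^{(0)}-\g\|_1\le C\sqrt{\frac{M\log N}N}\le C\sqrt{\frac{\log N}M}.
$$
With \eqref{sigmalip}, we have $\bE\,\sigma(\omega,\g)\le CT\sqrt{\log N}\,M^{-1/2}$ in both cases. By Lemma \ref{consistent}, the second term of \eqref{split} is at most $Cj(\log N)^{3/2}e^{C\lambda T}M^{-1/2}$.

Adding the bound of Proposition \ref{sample}, we arrive at
$$
\sup_{0\le t\le T}\dH\big(F^N_j(t),F^\pi_j(t)\big)\le Cj^{3/2}(\log N)^{3/2}e^{C\lambda T}M^{-1/2}.
$$
This proves (a) and (b). \qed

\section{Proof of Theorem \ref{main}}

We may assume that $N$ is large. Write $F:=F^N(0)$ and $\lambda:=\lambda_N$.

\smallskip\noindent
\textit{Step 1: small random translations.}
For $\zeta\in(\bR^{2d})^N$, let $W_\zeta$ be the phase space translation such that $W_\zeta^*z_iW_\zeta=z_i+\zeta_i$. The operators $Z_i^\zeta(t):=W_\zeta^*Z_i(t)W_\zeta$ solve \eqref{newton} with $z_i+\zeta_i$ in place of $z_i$. Let
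$$
\cD:=\max_i\sup_{t\le T}e^{-\beta t}\|X^\zeta_i(t)-X_i(t)\|.
$$
Lemma \ref{loglip}, applied to all unit vectors with $\nu=N$, gives
$$
\cD\le(1+T)|\zeta|+CT^2/N+C\lambda^2\beta^{-2}\cD.
$$
As before, it follows that $\|Z_i^\zeta(t)-Z_i(t)\|\le C\lambda e^{C\lambda T}(|\zeta|+1/N)$.

Now let the coordinates of $\zeta$ be independent centered Gaussians with a common variance at most $N^{-2}$. Then $\bE|\zeta|\le CN^{-1/2}$, and $F':=\bE\,W_\zeta FW_\zeta^*$ is symmetric. By Lemma \ref{husimi} and convexity, the solution of \eqref{Ns} starting from $F'$ satisfies
\be\label{shift}
\sup_{0\le t\le T}\dH\big(F^N_j(t),F'_j(t)\big)\le Cj^{3/2}(\log N)^{3/2}e^{C\lambda T}N^{-1/2}.
\ee

\smallskip\noindent
\textit{Step 2: convexity.}
Let $\mathsf b$ be the bound claimed in assertion (a) or (b). We take its constant $C\ge1$ at least as large as those of \eqref{shift}, Corollary \ref{examples} and Proposition \ref{local}. For a symmetric initial state $G$, set
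$$
\Delta(G):=\inf_\pi\,\sup\;\mathsf b^{-1}\dH\big(G_j(t),F^\pi_j(t)\big).
$$
The supremum is over $j$ and $t\in[0,T]$ in case (a), and also over $\Phi$ and $T$ in case (b).

The function $\Delta$ is convex, because the measures $\pi$ can be mixed. Since $\mathsf b\ge N^{-1/2}$, it is bounded by $\sqrt N$ and Lipschitz for the trace norm. It therefore satisfies Jensen's inequality. By \eqref{shift}, $\Delta(F)\le\Delta(F')+1$. It suffices to show that $\Delta(F')\le2$ for a suitable variance, since the theorem then holds with $4\mathsf b$ in place of $\mathsf b$.

\smallskip\noindent
\textit{Step 3: the range $\hbar\le N^{-2}$.}
Take the variance equal to $\hbar$. Comparing characteristic functions by means of \eqref{char} shows that
$$
F'=\int_{(\bR^{2d})^N}\Hus[F](a)\,|a\ra\la a|\,da.
$$
The function $\Hus[F]$ is symmetric, so $|a\ra\la a|$ can be replaced by its average over permutations. For that average, $\Delta\le1$ by Corollary \ref{examples} (ii), with $\pi$ the Dirac mass at $\frac1N\sum_l|a_l\ra\la a_l|$. Hence $\Delta(F')\le1$.

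\smallskip\noindent
\textit{Step 4: the range $N^{-2}\le\hbar\le1$.}
We locate all the particles, very coarsely. Let $\chi^2$ be the centered Gaussian density on $\bR^d$ with variance $N^2$ in each coordinate. For $(q,b)\in\bR^{2d}$, set
$$
k_{q,b}:=\chi(p-b)\chi(x-q),\qquad\hbox{ so that }\int k_{q,b}^*k_{q,b}\,dq\,db=I.
$$
The map $A\mapsto\int\chi(x-q)A\chi(x-q)\,dq$ multiplies the kernel of $A$ by $e^{-|x-x'|^2/8N^2}$. It is thus an average of Gaussian momentum translations of variance $\hbar^2/4N^2$. The same holds with $x$ and $p$ exchanged. Choose this variance in Step 1, and put $k_a:=k_{a_1}\otimes\dots\otimes k_{a_N}$ for $a\in(\bR^{2d})^N$. Then
$$
F'=\int k_aFk_a^*\,da=\int F^a\,\mathbf P(da),
$$
where $\mathbf P(da):=\Tr(k_aFk_a^*)\,da$ and $F^a$ is $k_aFk_a^*$ normalized to trace $1$. Using $[x,\chi(p-b)]=i\hbar\nabla\chi(p-b)$, one finds
$$
\int\|(z-(q,b))k_{q,b}\phi\|^2dq\,db\le\Big(dN^2+2dN^2+\frac{d\hbar^2}{2N^2}\Big)\|\phi\|^2\le4dN^2\|\phi\|^2.
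$$

In the state $F^a$, give particle $l$ the $l$th basis vector of $\bC^N$ as its label, and average over permutations. Call the result $\hat F^a$. With $h$ built from $a_1,\dots,a_N$,
$$
\int\Tr(h\hat F^a_1)\,\mathbf P(da)=\frac1N\sum_l\int\Tr(|z_l-a_l|^2F^a)\,\mathbf P(da)\le4dN^2.
$$
So $\hat F^a$ satisfies the hypothesis of Proposition \ref{local}, except for a set of $a$ of probability at most $4d/N^2$. Tracing out the labels in $\hat F^a$ gives the average $G^a$ of $F^a$ over permutations. Since $F'$ is symmetric, $F'=\int G^a\,\mathbf P(da)$. Therefore
$$
\Delta(F')\le\int\Delta(G^a)\,\mathbf P(da)\le1+4dN^{-3/2}\le2.
$$
The proof of Theorem \ref{main} is complete. \qed

\section{Final remarks}

The factor $e^{CT\sqrt{\log N}}$ comes only from the integral $\int ds/s$ in Lemma \ref{loglip}. If $\nabla K$ is H\"older continuous with exponent $\theta>0$, then $\|f_s\|_\infty\le Cs^{(\theta-1)/2}$ in \eqref{heat} for all the functions $f$ to which that lemma is applied. All the proofs then go through with $\lambda_\nu$ replaced by $1$. The exponential factors become $e^{CT}$, with $C$ depending also on $\theta$ and the H\"older norm. In that case the approximation remains valid up to times $c\log N$.

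We have not removed the factor $N^{o(1)}$ from our bounds. Proposition \ref{lower} shows that the exponent $1/2$ is optimal for the approximation by $\g(t)^{\otimes j}$. It does not exclude a better exponent in Theorem \ref{main}, where $\pi$ is free. For comparison, the law of the empirical measure gives $O(j^2/N)$ in classical mechanics \cite{GMR}. Nor do we know whether the exponent $1/4$ in Theorem \ref{main} (b) can be raised to $1/2$. Singular forces are outside the scope of the method.

\appendix

\section{Proof of Proposition \ref{lower}}

Choose $q\in\bR^d$ with $K(q)\ne0$. Then $q\ne0$, because $K$ is odd. Let $\g$ be the average of the projections on the coherent states centered at $(q,0)$ and $(0,0)$. Then $\g^{\otimes N}$ is a mixture of products of coherent states. In this mixture, the proportion $\theta$ of particles at $(q,0)$ is such that $N\theta$ is binomial with parameters $N$ and $1/2$.

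For a commuting tuple $X$ and $y\in\bR^d$, the spectral theorem gives $\|(K(X)-K(y))\Psi\|\le L\|(X-y)\Psi\|$. Apply this in \eqref{newton}, with $\Psi$ a product of coherent states. By Gronwall's lemma, $Z_i(t)$ stays within $O(\sqrt\hbar)$ in mean square of the classical trajectory. The same argument applies to the Hartree flow on the two coherent states in $\g$. As $\hbar\to0$, the Husimi functions therefore converge for $\MKo$ to the corresponding classical laws.

Classically, the particles move in two clusters, at the positions
$$
q+(1-\theta)(r(t)-q)\quad\hbox{ and }\quad-\theta(r(t)-q),
$$
where $\ddot r=K(r)$, $r(0)=q$ and $\dot r(0)=0$. The Vlasov solution consists of two atoms, at the same positions with $\theta=1/2$. For small $t>0$ we have $0<|r(t)-q|\le\min(1,|q|/2)$. Each particle is then at distance at least $|\theta-\frac12||r(t)-q|$ from both atoms. Hence
$$
\liminf_{\hbar\to0}\dH\big(F^N_1(t),\g(t)\big)\ge|r(t)-q|\;\bE|\theta-\tfrac12|.
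$$
By Khintchine's inequality, $\bE|\theta-\frac12|$ is bounded below by a positive constant times $N^{-1/2}$. \qed

\end{document}
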